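# Exponentially small gaps in the length spectrum of convex billiards. Complex flexes and the inner equation

Claude

*Autonomous unpublished manuscript*

## Abstract

A strictly convex billiard table has, for every $q\ge3$, periodic orbits that turn once around the table in $q$ bounces. If the table is analytic, their lengths differ by an exponentially small quantity $\Delta_q$. Martín, Ramírez-Ros and Tamarit-Sariol conjectured, on numerical evidence, that such differences behave like $q^{-3}e^{-rq}$ times a constant or oscillating factor.

We prove this law for a class of analytic tables that contains the generic algebraic tables of every degree $d\ge3$. The exponent and the oscillating factor are determined by the complex inflection points of the boundary. The remaining factor contains a universal Stokes constant, which we show to be positive. We also prove that $\Delta_q>0$ for every large $q$, even when the leading term cancels. Hence these tables have only finitely many resonant caustics with rotation number of the form $1/q$.

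## 1. Introduction

Let $\Gamma\subset\mathbb R^2$ be a real-analytic closed convex curve with curvature $\kappa>0$. A $(1,q)$-orbit of the billiard inside $\Gamma$ is a trajectory that closes after $q$ bounces and one turn. Such orbits exist for all $q\ge 3$ by Birkhoff's theorem. We denote by $\Delta_q$ the difference between the largest and the smallest of their lengths.

A *resonant $1/q$-caustic* is a convex curve all of whose tangent trajectories are $(1,q)$-orbits. Its existence forces $\Delta_q=0$, as happens in ellipses.

### 1.1 The periodic orbits close to the boundary

Marvizi and Melrose [MM82] proved that all $(1,q)$-orbits have the same asymptotic expansion for their length in powers of $1/q$. Thus $\Delta_q$ is beyond all orders. Martín, Ramírez-Ros and Tamarit-Sariol [MRT16a] proved an exponentially small upper bound for analytic tables.

In [MRT16b] the same authors computed the difference between the lengths of the two symmetric $(1,q)$-orbits in axisymmetric tables. They conjectured that generically it behaves like $q^{-3}e^{-rq}$ times a constant or an oscillating function. They also considered the zeros and singularities of the curvature in the Lazutkin parameter as a candidate for determining $r$. To our knowledge, no such formula has been proved for any non-elliptic table.

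Let $\mathcal L=\oint\kappa^{2/3}ds$. The Lazutkin parameter is $x=\mathcal L^{-1}\int\kappa^{2/3}ds\in\mathbb R/\mathbb Z$. Suppose that the complex flexes of $\Gamma$ closest to the real axis have parameters $\xi_j\pm i\delta$, $j=1,\dots,N$. Under Hypothesis (H) of Section 2.1 we prove

$$
\Delta_q=\frac{\Theta\mathcal L^3}{3}\,q^{-3}e^{-2\pi\delta q}\Big(\Big|\sum_{j=1}^Ne^{2\pi iq\xi_j}\Big|+o(1)\Big),\tag{1.1}
$$

where $\Theta>0$ does not depend on the table. No symmetry and no closeness to an ellipse are assumed.

The conjecture in [MRT16b] also relates $r$ to the Borel transform of the Marvizi–Melrose series. We do not address that part, nor tables that fail (H).

### 1.2 Resonant caustics and exponentially small phenomena

Resonant caustics are central in the work on Birkhoff's conjecture. The local rigidity theorems of [ADK16, KS18] assume them for all $q\ge 3$, and the global theorem of [BM22] assumes a foliation by caustics. Such results do not say which caustics are absent from a given table. Melnikov methods [R06] do say so, but for a fixed $q$ and a perturbation that is small in terms of $q$. Theorem 2.6 below concerns one fixed table and all large $q$.

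Complex flexes and quasihomogeneous local models already play a role in the classification of billiards with polynomial integrals, by Bialy and Mironov [BM17] and Glutsyuk [Gl21]. Here no first integral is assumed.

The guiding idea comes from the work of Baldomá, Giralt and Guardia on the Lagrange point $L_3$ [BGG21]. There, the limit motion is known only as the inverse of a multivalued integral. One finds its first complex singularities and derives near them an inner equation, free of the small parameter, whose Stokes constant gives the leading term. In our problem the integral is $\int\kappa^{2/3}ds$.

Inner equations and complex flow-box coordinates go back to Lazutkin [L84] and Gelfreich [Ge99]. See [BGM26] for a recent treatment of maps. We also use the invariants of parabolic germs introduced by Écalle and Voronin [V81].

### 1.3 Strategy to obtain the asymptotic formula

The proof has the following steps.

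- **A.** We continue the Lazutkin parametrization to a maximal strip and describe its singularities.
- **B.** We continue the billiard map. Ordinary points at infinity and ordinary points with isotropic tangent turn out to be harmless. At a flex we obtain the inner equation.
- **C.** We reduce the inner equation to a parabolic germ and prove $\Theta>0$ with the maximum principle.
- **D.** We measure the change of speed of a complex orbit that passes by a flex. Periodicity transfers this information to real orbits.
- **E.** We add the contributions of the flexes. When they cancel, we use a theorem of Ax.

Section 2 states the results. Sections 3–7 are devoted to Steps A–E, in this order.

## 2. Main results

### 2.1 The Lazutkin parametrization and its singularities

Let $\gamma(x)=(X(x),Y(x))$ be the Lazutkin parametrization of $\Gamma$, viewed as a map into $\mathbb{CP}^2$. A direction is *isotropic* if $dX^2+dY^2$ vanishes on it.

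**Definition 2.1.** A point of a smooth analytic branch is *regular* if the branch has contact of order exactly two with its tangent, and one of the following holds.

- (R1) The point is finite and the tangent is not isotropic.
- (R2) The point is at infinity in a non-isotropic direction, and the branch is transverse to the line at infinity.
- (R3) The point is finite and the tangent is isotropic.

The point is an *ordinary flex* if it is finite, the tangent is not isotropic, and the contact has order exactly three.

In a local parameter $t$,

$$
\omega:=(\kappa^{2/3}ds)^6=\frac{(X'Y''-X''Y')^4}{(X'^2+Y'^2)^3}\,dt^6 .
$$

This differential has order $0$ at points (R1) and (R2), order $-3$ at points (R3), and order $4$ at ordinary flexes. Hence, if $t=0$ corresponds to $x=x_0$, we can choose $t$ so that, respectively,

$$
t=x-x_0,\qquad t=(x-x_0)^2,\qquad t=(x-x_0)^{3/5}.\tag{2.1}
$$

**Hypothesis (H).** There are $\delta>0$ and points $x_j^*=\xi_j+i\delta$, with $\xi_1<\dots<\xi_N<\xi_1+1$ and $N\ge1$, such that the following holds. The map $\gamma$ continues holomorphically, with regular values, to a neighborhood of every point of $\{|\operatorname{Im}x|\le\delta\}/\mathbb Z$ other than the $x_j^*$ and their conjugates. As $x\to x_j^*$ in the strip, $\gamma(x)$ tends to an ordinary flex along a smooth branch.

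**Proposition 2.2.** *Let $\Gamma$ lie on an irreducible algebraic curve with normalization $C$. Assume that $C$ has at least one ordinary flex, and that each point of $C$ is regular, an ordinary flex, or a pole of $\omega$ of order at least $6$. Then (H) holds.*

*In particular, (H) holds if $\Gamma$ lies on a nonsingular projective curve of degree $d\ge3$ whose flexes are all ordinary, and which meets the line at infinity transversally in non-isotropic directions. The real polynomials of degree $d$ that fail these conditions lie in a proper algebraic subset.*

Poles are allowed so as to include curves such as $X^2+Y^2/b^2+\varepsilon Y^n=1$ with $n=3,4$, studied in [MRT16b]. Their points at infinity are poles of order $8$ and $6$, respectively.

### 2.2 Derivation of the inner equation

Describe a bounce by $(x,y)$, where $x$ is its parameter and $x-y$ is that of the previous bounce. Let $f(x,y)=(x_+,y_+)$ be the billiard map, so that $x_+=x+y_+$.

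Assume (H) and fix $\eta>0$ small. Let $\Pi$ be the cylinder $|\operatorname{Im}x|<\delta+3\eta$, slit along the vertical segments that start at $x_j^*$ and $\overline{x_j^*}$ and point away from the real axis. By (2.1), $\gamma$ continues to $\Pi$ with regular values. We may assume that it has only finitely many points (R3) there.

**Proposition 2.3.** *For small complex $y$, the map $f$ continues holomorphically as follows.*

1. *Over compact subsets of $\Pi$ without points (R3), $y_+=y+y^4A(x,y)$ with $A$ holomorphic.*
2. *Near a point (R3) there is a second chart, in which $f(\hat x,\hat y)=(\hat x+\hat y+O(\hat y^4),\ \hat y+O(\hat y^4))$ is holomorphic. Over an annulus around the point, $\hat x=x+O(y^2)$ and $\hat y=y+O(y^3)$.*
3. *Put $w=x-x_j^*$ and $z=w/y$. For $w$ and $1/z$ small,*
$$
y_+/y=1+z^{-3}B_j(1/z,w^{3/5}),
$$
*with $B_j$ holomorphic at $(0,0)$. If $B_j$ is replaced by $B_j(1/z,0)$, three consecutive values of $t=w^{3/5}$ satisfy*
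$$
t_-^2+t_-t+t\,t_++t_+^2=4t^2.\tag{2.2}
$$

We call (2.2) the *inner equation*. It depends neither on the table nor on the flex. In the variables $(z,y)$ it reads

$$
(z,y)\mapsto\big(F(z),\,a(z)y\big),\qquad a(z)=1+O(z^{-3}),\qquad F(z)=1+\frac z{a(z)}=z+1+O(z^{-2}).
$$

### 2.3 The solutions of the inner equation and their difference

The Fatou coordinates

$$
\Phi^\pm(z)=\lim_{n\to\infty}\big(F^{\pm n}(z)\mp n\big)=z+O(1/z)
$$

are holomorphic for large $|z|$ with $|\arg(\pm z)|<3\pi/4$. They are real on the real axis and satisfy $\Phi^\pm\circ F=\Phi^\pm+1$. For $\operatorname{Im}\zeta\ll0$ and $\zeta=\Phi^-(z)$, set

$$
\mathcal H(\zeta)=\Phi^+(z),\qquad \mathcal V(\zeta)=\prod_{n\in\mathbb Z}a(F^n(z)).
$$

Thus $\mathcal V$ is the ratio between the outgoing and the incoming speed. The functions $\mathcal H(\zeta)-\zeta$ and $\mathcal V(\zeta)-1$ are $1$-periodic and tend to zero as $\operatorname{Im}\zeta\to-\infty$.

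**Theorem 2.4.** *There is $\Theta>0$ such that*

$$
\mathcal H(\zeta)=\zeta-\Theta e^{-2\pi i\zeta}+O(e^{4\pi\operatorname{Im}\zeta}),\qquad
\mathcal V(\zeta)=1+v\,e^{-2\pi i\zeta}+O(e^{4\pi\operatorname{Im}\zeta}),
$$

*where $v=-2\pi i\Theta/3$.*

### 2.4 The lengths of the periodic orbits

**Theorem 2.5.** *Assume (H). There are numbers $\ell_q$ such that every $(1,q)$-orbit with a vertex at $\gamma(x)$ has length*

$$
\ell_q-\frac{\Theta\mathcal L^3}{6}\,q^{-3}e^{-2\pi\delta q}\Big(\sum_{j=1}^N\cos2\pi q(x-\xi_j)+o(1)\Big),\tag{2.3}
$$

*uniformly as $q\to\infty$. Moreover, (1.1) holds.*

Suppose that the table is symmetric under $x\mapsto-x$. Its two symmetric $(1,q)$-orbits have vertices at $0$ and at $1/(2q)+O(q^{-2})$. By (2.3), their lengths differ by

$$
-\tfrac13\Theta\mathcal L^3q^{-3}e^{-2\pi\delta q}\Big(\sum_j\cos2\pi q\xi_j+o(1)\Big).
$$

This is the law conjectured in [MRT16b], with $r=2\pi\delta$.

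The sum in (1.1) has mean square $N$ with respect to $q$, but it may vanish for particular $q$. The next result covers those periods too.

**Theorem 2.6.** *Assume (H). Then $\Delta_q>0$ for all sufficiently large $q$. In particular, the table has only finitely many resonant $1/q$-caustics.*

## 3. Analytic continuation of the boundary

In this section we prove Proposition 2.2. Remove from $C$ the poles of order at least $6$. On the remaining surface, the length element $|\omega|^{1/6}$ defines a complete metric. Every continuation of $\gamma$ satisfies $\gamma^*\omega=\mathcal L^6dx^6$, so it is Lipschitz for this metric.

Let $\delta>0$ be the supremum of the half-widths of the strips to which $\gamma$ continues with regular values. Join $\gamma(0)$ to a flex by a path of finite length whose interior contains only points (R1). Integrating $\mathcal L^{-1}\omega^{1/6}$ along it gives a bounded path in the $x$-plane. If $\delta=\infty$, then $\gamma$ maps this path onto the original one and reaches the flex, which is a contradiction. Hence $\delta<\infty$.

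By completeness, $\gamma$ extends continuously to the closed strip. Near a boundary point $x_0$, one of the relations (2.1) holds. If $\gamma(x_0)$ is regular, this relation continues $\gamma$ across $x_0$ with regular values. If $\gamma(x_0)$ is a flex, it shows that $x_0$ is isolated among such points. So there are finitely many of them, and there is at least one by the maximality of $\delta$. This is (H).

A nonsingular curve of degree $d\ge3$ has flexes, so the second assertion follows from the first. Finally, it is classical that a general curve of degree $d$ is nonsingular and has only flexes of contact order three. A general projective transformation then gives the required position with respect to the line at infinity and the isotropic directions. The conditions therefore hold on a nonempty Zariski open set, which proves the last assertion. ∎

## 4. The billiard map in the complex domain

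This section is devoted to Proposition 2.3. Let $\varphi(x,x')$ be the angle of the chord joining $\gamma(x)$ and $\gamma(x')$, and let $\vartheta(x)=\varphi(x,x)$. The reflection law is

$$
\varphi(x_-,x)+\varphi(x,x_+)=2\vartheta(x).\tag{4.1}
$$

It is invariant under complex rigid motions, which we use to normalize the branches.

**Points (R1).** A chord spanning an arc of length $\sigma$ has angle $\vartheta+\kappa\sigma/2+\kappa_s\sigma^2/6+O(\sigma^3)$. Since $ds/dx=\mathcal L\kappa^{-2/3}$, the quadratic term disappears in the Lazutkin parameter [L73]:

$$
\varphi(x,x+y)=\vartheta(x)+\tfrac12\vartheta'(x)y+O(y^3),\qquad\vartheta'(x)\neq0.\tag{4.2}
$$

The cubic terms in (4.1) are odd in the step, so the implicit function theorem gives $y_+=y+O(y^4)$.

**Points (R2).** Write the branch as $X=1/t$, $Y=tk(t)$ with $k(0)\ne0$. Then $\varphi=tt'k_1(t,t')$, with $k_1$ holomorphic and $k_1(0,0)\neq0$. Dividing (4.1) by $t$ gives

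$$
t_-k_1(t_-,t)+t_+k_1(t,t_+)=2t\,k_1(t,t).
$$

This determines $t_+$ holomorphically. By (2.1), $x$ is a local coordinate, so $y_+$ is holomorphic in $(x,y)$. The Taylor coefficients of $y_+-y$ of order at most three in $y$ vanish at the neighboring points (R1), hence identically. This proves Item 1.

**Points (R3).** Use the isotropic coordinates $X\pm iY$, ordered so that the tangent has slope zero. Let $m(t,t')$ be the slope of a chord. The slope $\mu=m(t,t)$ of the tangent is a local parameter on the branch. In this parameter, by symmetry,

$$
m(\mu,\mu')=\tfrac12(\mu+\mu')+O(|\mu|^2+|\mu'|^2).
$$

The reflection law says that the product of the slopes of two consecutive chords is $\mu^2$.

Let $\sigma_n^2$ be the slope of the chord from the $n$-th bounce to the next. We choose the signs so that $\mu_n=\sigma_{n-1}\sigma_n$. Then

$$
\sigma_n^2=m(\sigma_{n-1}\sigma_n,\ \sigma_n\sigma_{n+1}).
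$$

The right side is divisible by $\sigma_n$. After division we obtain a holomorphic recurrence $\sigma_{n+1}=2\sigma_n-\sigma_{n-1}+O(|(\sigma_{n-1},\sigma_n)|^3)$.

By (2.1), $\sqrt\mu$ is a local coordinate in the $x$-plane. Define $\tilde x_n$ by $\sqrt\mu(\tilde x_n)=\sigma_n$, so that the tangent at $\tilde x_n$ is parallel to the chord. The recurrence for $\tilde x_n$ is holomorphic. Over an annulus around the point, (4.2) gives

$$
\tilde x_n=x_n+\tfrac12y_{n+1}+y_{n+1}^2\,c(x_n,y_{n+1})
$$

with $c$ holomorphic. By Item 1, the first difference of $\tilde x_n$ is $y_n+O(y_n^3)$, and its second difference is $O(y_n^4)$. The latter property extends to the whole disc by the identity theorem. Item 2 follows with $\hat x=(\tilde x_{n-1}+\tilde x_n)/2$ and $\hat y=\tilde x_n-\tilde x_{n-1}$.

**Flexes.** By (2.1), $t=w^{3/5}$ is a local parameter. Since the contact has order three, after a rotation

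$$
\varphi=c_0(t^2+tt'+t'^2)+O(|(t,t')|^3),\qquad c_0\neq0.
$$

Divide (4.1) by $c_0t^2$. The result is a holomorphic equation in $(t,\,t_-/t,\,t_+/t)$, which for $t=0$ is (2.2) divided by $t^2$. It can be solved for $t_+/t$ near $(0,1,1)$. Thus $w_+/w$ is a holomorphic function of $(y/w,w^{3/5})$. Its expansion in $y/w$ is $1+y/w+O((y/w)^4)$, by Item 1 and the identity theorem. This is Item 3. ∎

## 5. Analysis of the inner equation

We split the proof of Theorem 2.4 into two parts. First we express $\mathcal V$ in terms of $\mathcal H$. Then we study $\mathcal H$.

### 5.1 The change of speed

Equation (2.2) implies the Euler–Lagrange equation of the generating function $(t'^3-t^3)^2/(t'-t)$. Therefore it preserves the form

$$
(t-t_-)(2t+t_-)(t+2t_-)\,dt_-\wedge dt .
$$

Substitute $t=(zy)^{3/5}$ and $t_-=((z-1)y)^{3/5}$. Up to a constant, the form becomes $y^2\beta(1/z)\,dy\wedge dz$, with $\beta$ holomorphic and $\beta(0)=1$. Hence

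$$
a(z)^3\,F'(z)\,\beta(1/F(z))=\beta(1/z).
$$

Multiply this identity along an orbit, from $z_{-n}$ to $z_{n-1}$. Since $(\Phi^\pm)'\to1$ at the two ends, $(F^{2n})'(z_{-n})\to\mathcal H'(\zeta)$. We obtain

$$
\mathcal V^3\,\mathcal H'=1 .
$$

So the formula for $\mathcal V$ follows from the one for $\mathcal H$.

### 5.2 Positivity of the Stokes constant

Use the variable $\rho=t/t_-$, so that $z=(1-\rho^{-5/3})^{-1}$ near $\rho=1$. Put $P(\rho)=\rho^2+\rho-2$. Equation (2.2) becomes $P(\rho_+)=-P(1/\rho)$, and $F$ is represented by

$$
F(\rho)=-\tfrac12+\sqrt{\tfrac94-P(1/\rho)}.
$$

**A global Fatou coordinate.** If $|u|\le1$ and $u\ne1$, then $\operatorname{Re}P(u)<0$. Hence $F$ is holomorphic near every point of $\{|\rho|\ge1\}\setminus\{1\}$, including $\infty$. It maps this set into

$$
\mathcal B=\{\operatorname{Re}P>0,\ \operatorname{Re}\rho>-\tfrac12\}\subset\{\operatorname{Re}\rho>1\}.
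$$

For real $\rho>1$ we have $1<F(\rho)<\rho$, so these orbits tend to $1$. By Vitali's theorem, all orbits in $\mathcal B$ tend to $1$. Thus the limit defining $\Phi^+$ extends it holomorphically to $\{|\rho|\ge1\}\setminus\{1\}$.

The harmonic function $H=-\operatorname{Im}\Phi^+$ satisfies $H\circ F=H$. It vanishes on $(1,\infty)$ and at $\infty$. Moreover,

$$
H(\rho)>0\qquad\text{if}\quad \operatorname{Im}\rho>0,\quad|\rho|\ge1,\quad|\rho+1|>1.\tag{5.1}
$$

Indeed, $\operatorname{Im}P(u)=(2\operatorname{Re}u+1)\operatorname{Im}u$, and $|\rho+1|>1$ means $\operatorname{Re}(1/\rho)>-1/2$. So the forward orbit of such a point stays in the upper half-plane. It eventually has $\operatorname{Re}z$ large and $\operatorname{Im}z<0$. There $\operatorname{Im}\Phi^+<0$, because $\Phi^+$ is real on the real axis and its derivative is close to $1$.

**A comparison function.** Define

$$
S(\rho)=-\tfrac12+\sqrt{\tfrac94-\overline{P(\rho)}},\qquad
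\mathcal T=\{\operatorname{Im}\rho>0,\ \operatorname{Re}\rho>-\tfrac12,\ |\rho|>1,\ \operatorname{Re}P<0\}.
$$

The domain $\mathcal T$ is bounded by an arc of the unit circle, a branch of the hyperbola $\operatorname{Re}P=0$, and a vertical half-line. The first two are tangent at $\rho=1$. Since $S(\mathcal T)\subset\mathcal B$, the function $D=H-H\circ S$ is harmonic in $\mathcal T$. Its boundary values are as follows.

- On the hyperbola, $S(\rho)=\rho$, so $D=0$.
- On the circle, $S(\rho)=F(\rho)$, so $D=0$.
- On the half-line $\operatorname{Re}\rho=-1/2$, $P(\rho)$ is real and so is $S(\rho)$. Hence $D=H>0$, by (5.1).
- As $\rho\to\infty$, also $S(\rho)\to\infty$, so $D\to0$.

It remains to examine the cusp at $\rho=1$. Near it, $F$ is the composition of the involutions $\rho\mapsto1/\bar\rho$ and $S$. In the variable $z$ these are

$$
z\mapsto1-\bar z,\qquad S(z)=2-\bar z+O(z^{-2}).
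$$

Thus the cusp is a half-strip $\frac12<\operatorname{Re}z<1+o(1)$, $\operatorname{Im}z\to-\infty$. From $F\circ S=S\circ F^{-1}$ we get $\Phi^+\circ S=2-\overline{\Phi^-}$. Therefore, with $\zeta=\Phi^-(z)$,

$$
D=-\operatorname{Im}\big(\mathcal H(\zeta)-\zeta\big)\tag{5.2}
$$

in the cusp. In particular $D\to0$ there. The maximum principle now gives $D>0$ in $\mathcal T$.

**The first harmonic.** By (5.2), $\mathcal H(\zeta)-\zeta$ is not identically zero. Let $\theta e^{-2\pi ik\zeta}$, with $k\ge1$ and $\theta\ne0$, be its first nonzero Fourier term. Dividing (5.2) by $e^{2\pi k\operatorname{Im}\zeta}$ and letting $\operatorname{Im}\zeta\to-\infty$ gives

$$
-\operatorname{Im}(\theta e^{-2\pi iks})\ge0\qquad\text{for all } s\in[\tfrac12,1].
$$

This is impossible for $k\ge2$. For $k=1$ it forces $\theta$ to be real and negative. Theorem 2.4 follows with $\Theta=-\theta$. ∎

## 6. The passage by a flex

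From now on we assume (H) and write

$$
h=1/q,\qquad\epsilon=e^{-2\pi\delta q}.
$$

All estimates are uniform for large $q$. Choose $b_0<\xi_1<b_1<\dots<\xi_N<b_N=b_0+1$ so that the lines $\operatorname{Re}x=b_j$ contain no point (R3) of $\Pi$.

### 6.1 Flow-box coordinates

**Lemma 6.1.** *There is $c>0$ such that, for each $b=b_j$, there is a holomorphic map*

$$
G_b(\tau,E)=\big(b+E\tau+O(h^2),\ E+O(h^3)\big)
$$

*on $|\operatorname{Re}\tau|<4$, $|\operatorname{Im}\tau|<(\delta+\eta)q$, $|E-h|<ch$. It is real for real arguments and satisfies $f(G_b(\tau,E))=G_b(\tau+1,E)$.*

*Proof.* Write $G_b=(b+E\tau+u_1,\,E+u_2)$ and $g=y^4A(x,y)$. The equations to be solved are

$$
u_2(\tau+1)-u_2(\tau)=g\circ G_b,\qquad u_1(\tau+1)-u_1(\tau)=u_2+g\circ G_b .
$$

For a Hölder function $\psi$ on $i\mathbb R$, supported in an interval of length $O(q)$, put

$$
\mathcal S\psi(\tau)=\frac1{2i}\int_{i\mathbb R}\psi(\sigma)\cot\pi(\sigma-\tau)\,d\sigma,\qquad0<\operatorname{Re}\tau<1 .
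$$

By the Plemelj–Privalov theorem, $\mathcal S\psi$ extends to the closed strip and $\|\mathcal S\psi\|\le Cq\|\psi\|$ in $C^{1/2}$ norms. It also satisfies $\mathcal S\psi(\sigma+1)-\mathcal S\psi(\sigma)=\psi(\sigma)$ on $i\mathbb R$.

Let $\chi$ be an even smooth cutoff on $i\mathbb R$ with uniformly bounded derivative. We take it equal to $1$ for $|\sigma|\le(\delta+\eta)q+1$ and to $0$ for $|\sigma|\ge(\delta+\eta)q+2$. If $c$ is small, $b+E\sigma$ stays in a compact region of Proposition 2.3(1) for $\sigma\in\operatorname{supp}\chi$. Consider the map

$$
\tilde u_2=\mathcal S(\chi\,g\circ G_b),\qquad\tilde u_1=\mathcal S\big(\chi\,(\tilde u_2+g\circ G_b)\big),
$$

with the norm $h^{-2}\|u_1\|+h^{-3}\|u_2\|$. We have $g=O(h^4)$, $\partial_xg=O(h^4)$ and $\partial_yg=O(h^3)$, with the corresponding Cauchy estimates for second derivatives. So the image of $0$ has norm $O(1)$, and the Lipschitz constant on any fixed ball is $O(h^2)$.

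The fixed point is holomorphic in $E$ and commutes with complex conjugation. It satisfies the required equations on the part of $i\mathbb R$ where $\chi=1$. We extend it to the adjacent strips by applying $f^{\pm1}$. The extension is continuous, hence holomorphic by Morera's theorem. ∎

We take $G_{b_N}=G_{b_0}+(1,0)$. In the variables $((x-b)/y,\ y/h)$, the map $G_b$ is $O(h)$-close to the identity. On a slightly smaller domain, which we call the *box at $b$*, it therefore has an inverse

$$
\tau=(x-b)/y+O(h),\qquad E=y+O(h^3).
$$

We extend these coord,inates along orbits by $\tau\circ f=\tau+1$ and $E\circ f=E$. Those of the box at $b_j$ are denoted by $(\tau_j,E_j)$.

### 6.2 The transition maps

The incoming and outgoing coordinates at the $j$-th flex are

$$
(\zeta,E)=\Big(\tau_{j-1}-\frac{x_j^*-b_{j-1}}{E_{j-1}},\,E_{j-1}\Big),\qquad
(\zeta',E')=\Big(\tau_j-\frac{x_j^*-b_j}{E_j},\,E_j\Big).
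$$

We also put $\alpha=\zeta+i\delta/E$ and $\alpha'=\zeta'+i\delta/E'$, which are real on real orbits. Define

$$
U=\zeta'-\zeta,\qquad W=E'/E-1 .
$$

**Lemma 6.2.** *There is $K>0$ such that $U$ and $W$ are holomorphic and $1$-periodic in $\alpha$ on the set $|\operatorname{Im}\alpha|\le\delta q-K$, $|E-h|<h^2$. If in addition $\operatorname{Im}\alpha\ge-\delta q/2$, then*

$$
U=O(|\operatorname{Im}\zeta|^{-1}),\qquad W=O(|\operatorname{Im}\zeta|^{-2}).\tag{6.1}
$$

*On any fixed line $\operatorname{Im}\zeta=-K'$ with $K'$ large, $W\to\mathcal V(\zeta)-1$ uniformly as $q\to\infty$.*

*Proof.* Let $\operatorname{Im}\alpha\ge-\delta q/2$. Shifting $\alpha$ by an integer, we may start in the box at $b_{j-1}$. Along the orbit put $z_n=(x_n-x_j^*)/y_n$. Then $z_0=\zeta+O(h)$ and $y_0=E(1+O(h^2))$.

When the orbit enters a small fixed disc around a point (R3), we use the second chart until it leaves the disc of twice the radius. There are boundedly many changes of chart. Each one alters $z$ by $O(h)$, and $y$ by a factor $1+O(h^2)$. By Proposition 2.3, each step satisfies

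$$
z_{n+1}=z_n+1+O(z_n^{-2}),\qquad y_{n+1}=y_n\big(1+O(z_n^{-3})\big).
$$

This includes the steps far from the flex, where $|z_n|$ is comparable to $q$. Since $\sum_n|\zeta+n|^{-k}=O(|\operatorname{Im}\zeta|^{1-k})$ for $k=2,3$, induction gives

$$
z_n=\zeta+n+O(|\operatorname{Im}\zeta|^{-1}),\qquad y_n=E\big(1+O(|\operatorname{Im}\zeta|^{-2})\big).
$$

These bounds keep the orbit where Proposition 2.3 applies. Indeed, $x_n=x_j^*+y_nz_n$ passes below $x_j^*$ with $|z_n|\ge K/2$, and it stays within $O(K^{-2})$ of a horizontal segment. For $K$ large, the orbit reaches the box at $b_j$ in $O(q)$ steps. There $z_n=\zeta'+n+O(h)$ and $y_n=E'(1+O(h^2))$. This proves (6.1).

The result does not depend on where the charts are changed, nor on which point of the orbit is used in the last box. So it is holomorphic and periodic. The remaining values of $\alpha$ are treated by complex conjugation, with $\overline{x_j^*}$ in place of $x_j^*$.

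Finally, fix $\operatorname{Im}\zeta=-K'$ and a large $R$. The steps with $|z_n|>R$ change $z_n-n$ by $O(1/R)$, and $y_n$ by a factor $1+O(R^{-2})$. The same holds for the inner map. In the other $O(R)$ steps $w=O(Rh)$, so they converge to steps of the inner map. Let $q\to\infty$ and then $R\to\infty$. ∎

**Corollary 6.3.** *There are holomorphic functions $w_0(E)=O(h^2)$ and $u_0(E)=O(h)$ on $|E-h|<h^2$ such that, for real $\alpha$ and $E$,*

$$
W=w_0(E)+2\operatorname{Re}\big(ve^{-2\pi i\zeta}\big)+o(\epsilon),\qquad\alpha'-\alpha=u_0(E)+O(q\epsilon).\tag{6.2}
$$

*For complex arguments with $-\delta q/2\le\operatorname{Im}\alpha\le\delta q-K-1$,*

$$
W=(v+o(1))e^{-2\pi i\zeta}+O(e^{4\pi\operatorname{Im}\zeta})+O(h^2).\tag{6.3}
$$

*Proof.* Write $W=\sum_nw_n(E)e^{2\pi in\alpha}$. By (6.1) and conjugation, $W$ is bounded on the whole strip. Hence $|w_n|\le Ce^{-2\pi|n|(\delta q-K)}$. On the line $\operatorname{Im}\alpha=0$, (6.1) gives $w_0=O(h^2)$.

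Computing $w_{-1}$ on the line $\operatorname{Im}\zeta=-K'$ and using Theorem 2.4 gives $w_{-1}e^{2\pi\delta/E}\to v$. This proves both formulas for $W$.

The function $\alpha'-\alpha=U+i\delta(1/E'-1/E)$ is $O(q)$ on the whole strip and $O(h)$ on $\operatorname{Im}\alpha=0$. Its Fourier series gives the second formula in (6.2). ∎

## 7. Proof of the main theorems

### 7.1 Proof of Theorem 2.5

A $(1,q)$-orbit has at least one step $y_n\le h$. Since $y_+=y+O(y^4)$ and the steps add up to $1$, all of them equal $h+O(h^3)$. In particular $e^{2\pi iqx}$ has the same value, up to $O(h)$, at all its vertices. So it suffices to consider vertices in $I=[b_0-2h,b_0+2h]$.

**The reduced length.** For $x\in I$ and $|y-h|<h^2$, the $q$-th iterate satisfies $x_q=x+qy+O(h^2)$. By Rouché's theorem there is a unique $y=y(x)$ in this disc with $x_q=x+1$. It is real and equals $h+O(h^3)$. Let $\ell(x)$ be the length of the resulting closed polygon. The critical points of $\ell$ are exactly the vertices in $I$ of the $(1,q)$-orbits.

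By (4.2), the angle of incidence of the bounce $(x,y)$ is $\psi(x,y)=\frac12\kappa s'y+O(y^3)$, where $s'=ds/dx$. Note that $\kappa^2s'^3=\mathcal L^3$. The first variation formula gives

$$
\ell'(x)=s'\big[\cos\psi(x,y_q)-\cos\psi(x,y)\big]=-\tfrac14\mathcal L^3h\,(y_q-y)\,(1+O(h)).\tag{7.1}
$$

**The return map.** Write $(x,y(x))=G_{b_0}(\tau,E)$. Then $E=h+O(h^3)$ and $\tau=q(x-b_0)+O(h)$. At the $j$-th flex, $\alpha=q(x-\xi_j)+O(h)$.

We compose the $N$ transitions (6.2). If only $w_0$ and $u_0$ are kept, the composition has the form

$$
(\tau,E)\mapsto(\tau-T(E),\ E+M(E)),\qquad T(E)=1/E+O(h),\quad M(E)=O(h^3),
$$

with $T$ and $M$ holomorphic on $|E-h|<h^2/2$. Cauchy estimates give $T'=-q^2(1+O(h))$ and $M'=O(h)$ near $h$. The same estimates apply to the partial compositions. Restoring the other terms of (6.2), we get

$$
\tau_N=\tau-T(E)+O(q\epsilon),\qquad E_N-E=M(E)+h\epsilon\big(Q(x)+o(1)\big),\tag{7.2}
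$$

where

$$
Q(x)=\sum_j2\operatorname{Re}\big(ve^{-2\pi iq(x-\xi_j)}\big)=-\frac{4\pi\Theta}3\sum_j\sin2\pi q(x-\xi_j).
$$

**The mean term.** The points $G_{b_0}(\tau,E)$ and $G_{b_0}(\tau_N+q,E_N)$ have the same first coordinate. By Lemma 6.1 and Cauchy estimates,

$$
\tau_N+q-\tau=O(q|E_N-E|),\qquad y_q-y=(E_N-E)(1+O(h)).
$$

Let $E_*=h+O(h^3)$ solve $T(E_*)=q$. The first equation in (7.2) then gives $|E-E_*|\le Ch(\epsilon+|E_N-E|)$. Hence $|M(E)-M(E_*)|\le Ch^2(\epsilon+|E_N-E|)$, and

$$
y_q-y=M(E_*)(1+O(h))+h\epsilon\big(Q(x)+o(1)\big).\tag{7.3}
$$

Let $x'<x''$ be consecutive vertices in $I$ of one $(1,q)$-orbit. At $x'$ the left side of (7.3) vanishes, so $M(E_*)=O(h\epsilon)$. Also $\ell(x')=\ell(x'')$ and $x''-x'=h(1+o(1))$. Integrating (7.1) over $[x',x'']$, and using that $Q$ has zero mean, we obtain $M(E_*)=o(h\epsilon)$.

Consequently,

$$
\ell'(x)=\frac{\pi\Theta\mathcal L^3}{3}\,h^2\epsilon\Big(\sum_j\sin2\pi q(x-\xi_j)+o(1)\Big),\qquad x\in I.
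$$

Integration shows that $\ell(x)$ is given by (2.3) on all of $I$. This proves the first assertion and the upper bound in (1.1). The maximum and the minimum of $\ell$ on $[x',x'']$ are attained at critical points, because the endpoints are critical. This gives the lower bound. ∎

### 7.2 Proof of Theorem 2.6

We use the following result.

**Theorem (Ax [A71]).** *Let $f_1,\dots,f_n$, $n\ge1$, be holomorphic functions on a domain of $\mathbb C$, linearly independent over $\mathbb Q$ modulo constants. Then $\mathbb C(f_1,\dots,f_n,e^{f_1},\dots,e^{f_n})$ has transcendence degree at least $n+1$ over $\mathbb C$.*

Suppose that $\Delta_q=0$ along a sequence $q\to\infty$. Then $\ell$ is constant on $[x',x'']$, and every point of this interval is a vertex of a $(1,q)$-orbit. We continue this family of orbits into the complex domain.

Let $\zeta_j$ be the incoming coordinate at the $j$-th flex. Put $\xi_{N+1}=\xi_1+1$, $d_j=\xi_{j+1}-\xi_j>0$ and $p_j=q^2(E_j-h)$. Note that $\sum_jd_j=1$. For $|p_j|<1$, the definitions in Section 6.2 give

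$$
\zeta_{j+1}=\zeta_j+U_j-d_j\big(q-p_j+O(h)\big),\qquad p_j-p_{j-1}=qW_j(1+O(h)).\tag{7.4}
$$

An orbit is $(1,q)$-periodic when $\zeta_{N+1}=\zeta_1-q$ and $p_N=p_0$.

Take $K_1$ large, $|p_0|\le1/2$, and $\zeta_1$ in the strip

$$
-\delta q-1<\operatorname{Im}\zeta_1<-\frac{\log q}{2\pi}-K_1 .
$$

By (6.1), (6.3) and induction on $j$, all the transitions are defined, and

$$
U_j=o(1),\qquad|p_j-p_{j-1}|\le Ce^{-2\pi K_1}+o(1).
$$

The equation $\zeta_{N+1}=\zeta_1-q$ reads $\sum_jd_jp_j=o(1)$. By Rouché's theorem it has a unique solution $p_0$ in the disc, holomorphic in $\zeta_1$. For this solution, $p_N-p_0$ vanishes on the arc given by the real periodic orbits. Hence it vanishes on the whole strip.

Now set

$$
\zeta_j=-\frac{i\log q}{2\pi}-q(\xi_j-\xi_1)+\psi_j ,
$$

and regard $\psi_1$ as the independent variable. The functions $p_j$ and $\psi_j-\psi_1$ are uniformly bounded. Along a subsequence they converge locally uniformly on $\operatorname{Im}\psi_1<-K_1$, and $e^{2\pi iq(\xi_j-\xi_1)}\to c_j$ with $|c_j|=1$. By (6.3) and (7.4), the limits satisfy

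$$
\psi_{j+1}-\psi_j=d_jp_j,\qquad p_j-p_{j-1}=v\,c_j\,e^{-2\pi i\psi_j},\qquad j\in\mathbb Z/N\mathbb Z .
$$

Put $f_j=-2\pi i(\psi_j-\psi_1)$. Since $v\ne0$, these equations express each $e^{-2\pi i\psi_j}$ as a linear combination of $f_1,\dots,f_N$ with constant coefficients. As $e^{-2\pi i\psi_1}$ is not constant, some $f_j$ is not constant.

Choose among the $f_j$ a maximal family that is linearly independent over $\mathbb Q$ modulo constants. Let $n\ge1$ be its size and $\mathbb K$ the field it generates over $\mathbb C$. Then $\mathbb K$ contains every $f_j$, hence every $e^{-2\pi i\psi_j}$, hence every $e^{f_j}$. But $\mathbb K$ has transcendence degree at most $n$, which contradicts Ax's theorem. Thus $\Delta_q>0$ for all large $q$.

Finally, a resonant $1/q$-caustic gives a $(1,q)$-orbit through every point of $I$. Then $\ell'\equiv0$ and $\Delta_q=0$, so such a caustic cannot exist for large $q$. ∎
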